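\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\vxi}{\boldsymbol\xi}
\newcommand{\veta}{\boldsymbol\eta}
\newcommand{\vb}{\boldsymbol b}
\newcommand{\vh}{\boldsymbol h}
\newcommand{\vm}{\boldsymbol m}
\newcommand{\vn}{\boldsymbol n}
\newcommand{\vp}{\boldsymbol p}
\newcommand{\vu}{\boldsymbol u}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\vx}{\boldsymbol x}
\newcommand{\vy}{\boldsymbol y}
\newcommand{\bn}{\mathbf 0}

\title[The optimal rate for inhomogeneous quadratic forms]
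{The optimal rate in an inhomogeneous Oppenheim problem
and application to pair correlation at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\geq2$, $\al\in\R^k$ and $Q=|\vm-\al|^2-|\vm'-\al|^2$.
We count, with smooth weights, the integer points of size $T$ at which $Q$ has size
$\delta$, uniformly in $\al$ and in $T^{-k}\leq\delta\leq T$.
For every $\al$ of Roth type and every $k\geq3$, the best possible power saving at the
scale of the mean spacing is shown to be $2(k-1)/(k+1)$. For $k=2$ it lies between
$1/2$ and $2/3$. This applies to all algebraic $\al$ with $1,\alpha_1,\ldots,\alpha_k$
linearly independent over $\Q$.
We deduce that for $k\geq3$ the levels $|\vm-\al|^2$ have Poisson pair correlation at
all scales down to the smallest gap, and that for $k\geq2$ their number variance is
Poissonian at all scales up to Berry's saturation scale.
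\end{abstract}

\maketitle

\section{Introduction}

Ratner's measure classification \cite{Ratner} underlies the quantitative forms of the
Oppenheim conjecture due to Eskin, Margulis and Mozes \cite{EMM98}, \cite{EMM05}, and
their inhomogeneous analogues \cite{MarklofI}, \cite{MarklofII}, \cite{MM}.
Effective equidistribution theorems have since supplied power saving error terms in
several of these problems; cf.\ \cite{SV}, \cite{LMW}, \cite{LMWY}.
The exponents obtained in this way are small, and give no indication of the true size
of the error. In this paper we determine the true exponent for a family of inhomogeneous
forms of signature $(k,k)$, $k\geq3$, under an explicit Diophantine condition.

Let us describe the family. For $k\geq2$ and $\al\in\R^k$, the numbers
\begin{align*}
\lambda_{\vm}=|\vm-\al|^2\qquad(\vm\in\Z^k)
\end{align*}
are, up to scaling, the energy levels of a particle on a cubic torus with
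Aharonov--Bohm flux $\al$. The conjecture of Berry and Tabor \cite{BT} predicts that
for generic $\al$ they behave locally like a Poisson process. Their two-point
statistics are governed by the form
\begin{align*}
Q(\vm,\vm')=|\vm-\al|^2-|\vm'-\al|^2.
\end{align*}
Near the energy $T^2$ the mean spacing of the levels is of order $T^{2-k}$.

Write $\langle\cdot\rangle$ for the distance, in the maximum norm, to the nearest integer
point. As in \cite{SV}, we call $\al$ \textit{$\kappa$-Diophantine} if
$\langle q\al\rangle\gg q^{-\kappa}$ for all $q\geq1$, and \textit{$\kappa'$-LFD} if
$\langle\vp\cdot\al\rangle\gg|\vp|^{-\kappa'}$ for all $\vp\in\Z^k\setminus\{\bn\}$.
The following result rests on Ratner's theorem and gives no rate.

\begin{thm}[Marklof {\cite[Thm.\ 1.6]{MarklofII}}]\label{MARKLOF}
Assume that $\al$ is $\kappa$-Diophantine with $(k-2)\kappa<1$, and that
$1,\alpha_1,\ldots,\alpha_k$ are linearly independent over $\Q$.
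Then the sequence $|\vm-\al|^k$ has the pair correlation of a Poisson process.
\end{thm}

Str\"ombergsson and Vishe \cite{SV} made the case $k=2$ effective. For test functions of
low regularity they save a power of $T$ with exponent at most $2/42799$.
They ask for the largest exponent that can be saved when the test functions are smooth
and $\al$ is suitably Diophantine \cite[Remark 1]{SV}. They also explain that their
method gives no rate for $k\geq3$. We address both problems.

Our results require some notation. Fix $C\geq10$. Let $\cF$ be the space of smooth
functions $F(\vx,\vy,s)$ on $\R^k\times\R^k\times\R$ which vanish unless $|\vx|\leq C$
and $|s|\leq C$, and for which all the norms
\begin{align*}
S_\nu(F)=\sum_{|\gamma|\leq\nu}\sup\,(1+|\vy|)^\nu|\partial^\gamma F(\vx,\vy,s)|
\end{align*}
are finite. For $F\in\cF$ and $T,\delta>0$ put
\begin{align*}
N=N(F;T,\delta)=\sum_{\substack{\vm,\vm'\in\Z^k\\ \vm\neq\vm'}}
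F\Bigl(\frac{\vm-\vm'}T,\frac{\vm+\vm'-2\al}{2T},\frac{Q(\vm,\vm')}\delta\Bigr).
\end{align*}
Let $M=M(F;T,\delta)$ be the integral of the same summand over $\R^{2k}$.
It has order of magnitude $\delta T^{2k-2}$. The arithmetic of $\al$ enters through
\begin{align*}
\sigma(T,\delta)&=\min\Bigl(T,\ \min_{q\geq1}\max\bigl(q\delta,T\langle q\al\rangle\bigr)\Bigr),\\
L(T,\delta)&=\max_{\vp\in\Z^k\setminus\{\bn\}}\frac T{|\vp|}
\min\Bigl(\frac T{|\vp|},\frac{\delta}{\langle2\vp\cdot\al\rangle}\Bigr).
\end{align*}

We say that $\al$ is of \textit{Roth type} if it is $(k+\ve)$-LFD for every $\ve>0$.
By Khintchine's transference principle, it is then $(\frac1k+\ve)$-Diophantine for every
$\ve>0$. Schmidt \cite{Schmidt} proved that $\al$ is of Roth type whenever
$1,\alpha_1,\ldots,\alpha_k$ are algebraic and linearly independent over $\Q$.
Almost every $\al$ is of Roth type as well.

Our two main theorems are the following.

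\begin{thm}\label{MAIN1}
Let $k\geq2$ and $\ve>0$. There is $\nu$ such that for all $\al\in\R^k$, $F\in\cF$,
$T\geq2$ and $T^{-k}\leq\delta\leq T$,
\begin{align}\label{MAIN1RES}
N-M\ll S_\nu(F)\,T^{k-2+\ve}
\Bigl(\delta T^k\sigma(T,\delta)^{1-k}+L(T,\delta)+E\Bigr).
\end{align}
Here $E=\min(\delta T^2,\delta^{-1/2}T^{3/2})$ if $\delta\leq T^\ve$, and $E=0$ otherwise.
The implied constant depends only on $k$, $C$, $\ve$.
If $\al$ is of Roth type then, with a constant depending also on $\al$,
\begin{align}\label{MAIN1ROTH}
N-M\ll S_\nu(F)\,T^{k-2+\ve}\Bigl((\delta T^k)^{\frac2{k+1}}+E\Bigr).
\end{align}
\end{thm}

\begin{thm}\label{MAIN2}
Let $k\geq2$, let $\al$ be of Roth type, and let $\delta=T^\gamma$ with $-k<\gamma\leq1$.
For every $\eta>0$ there is $F\in\cF$ such that
\begin{align*}
\limsup_{T\to\infty}\frac{|N-M|}{T^{k-2-\eta}(\delta T^k)^{\frac2{k+1}}}=\infty.
\end{align*}
\end{thm}

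Thus the first term in \eqref{MAIN1ROTH} cannot be improved by any power of $T$, for any
vector of Roth type. It dominates $E$ when $\delta\leq T^{-2/(k-1)}$, when
$\delta\geq T^{-(k-3)/(k+5)}$, and when $\delta>T^\ve$.
For $k\geq7$ these ranges cover every scale.

The proofs occupy Sections \ref{DIOPHSEC}--\ref{LOWERSEC} and use no homogeneous
dynamics. Once $\vh=\vm-\vm'$ is fixed, $Q$ is linear in $\vm'$. This observation is
familiar from work in which the parameters are averaged; cf.\ \cite{CLM}, \cite{Sarnak}.
We apply Poisson summation in $\vm'$ and separate the frequencies according to whether
they are parallel to $\vh$.

The parallel frequencies give a count of points in a lattice of rank $k+1$, weighted by
the greatest common divisor of $\vh$. The main difficulty is to control large common
divisors in a box whose sides may be a tiny power of the coefficients involved.
This is done in Section \ref{GCDSEC}, by an estimate in the spirit of Ekedahl's sieve
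\cite{Ekedahl} which is uniform in the coefficients. The multiples of one short lattice
vector are responsible for Theorem \ref{MAIN2}.
The other frequencies confine $\vh$ to rational planes of small height. There we use
Weil's bound, in the manner of Str\"ombergsson \cite{SASL}.

\vspace{5pt}

We turn to the applications, which are proved in Section \ref{APPLSEC}.
Let $\eta_k(\al)$ be the supremum of all $\eta$ such that, at the mean spacing
$\delta=T^{2-k}$, one has $N-M=O(T^{k-\eta})$ for every $F\in\cF$.
At this scale $M$ has order $T^k$.

\begin{cor}\label{EXPCOR}
If $\al$ is $\kappa$-Diophantine with $(k-2)\kappa<1$, and also $\kappa'$-LFD, then
\begin{align*}
\eta_k(\al)\geq\min\Bigl(\frac{(k-1)(1-(k-2)\kappa)}{1+\kappa},\
\frac{2(k-1)}{1+\kappa'},\ \max\bigl(k-2,\tfrac12\bigr)\Bigr)>0.
\end{align*}
If $\al$ is of Roth type, then
\begin{align*}
\eta_k(\al)=\frac{2(k-1)}{k+1}\quad\text{for }k\geq3,
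\qquad\text{and}\qquad \frac12\leq\eta_2(\al)\leq\frac23.
\end{align*}
\end{cor}

The next result concerns windows much shorter or much longer than the mean spacing.
Let $V_k$ be the volume of the unit ball in $\R^k$, and set
\begin{align*}
P(X,\delta)=\#\{\vm\neq\vm'\: :\: \lambda_{\vm},\lambda_{\vm'}\leq X,\
|\lambda_{\vm}-\lambda_{\vm'}|\leq\delta\}.
\end{align*}

\begin{cor}\label{SCALECOR}
Let $k\geq3$, let $\al$ be of Roth type, and let $\ve>0$. As $X\to\infty$,
\begin{align}\label{SCALERES}
P(X,\delta)\sim\frac{k^2V_k^2}{2(k-1)}\,\delta X^{k-1}
\end{align}
uniformly for $X^{-k/2+\ve}\leq\delta\leq X^{1/2}$, whereas $P(X,X^{-k/2-\ve})=0$ for
large $X$. For $k=2$, \eqref{SCALERES} holds for $X^{-1/6+\ve}\leq\delta\leq X^{1/2}$.
\end{cor}

The right hand side of \eqref{SCALERES} is the Poisson prediction.
Blomer and Radziwi\l\l\ \cite{BR} obtained asymptotics down to the smallest gaps for
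\textit{almost all} two-dimensional flat tori. Corollary \ref{SCALECOR} applies to
explicit spectra, such as that of $\al=(\sqrt2,\sqrt3,\sqrt5)$.
Recent results on pair correlation at the mean spacing in related models are due to
Kim, Marklof and Welsh \cite{KMW} and to Hille \cite{Hille}.

Finally we consider the number variance. Fix non-zero real functions
$\phi\in C_c^\infty(\R)$ and $\rho\in C_c^\infty(\R_{>0})$, with $\rho\geq0$. Put
\begin{align*}
n_\phi(t)=\sum_{\vm\in\Z^k}\phi\Bigl(\frac{\lambda_{\vm}-t}\delta\Bigr),\qquad
\overline n_\phi(t)=\int_{\R^k}\phi\Bigl(\frac{|\vy|^2-t}\delta\Bigr)\,d\vy.
\end{align*}
For a Poisson process with the same mean density, the variance of $n_\phi(t)$ equals
$\overline n_{\phi^2}(t)$. Berry \cite{Berry} predicted that this law persists until
$\delta$ reaches the order $\sqrt t$, where the variance saturates.
See \cite{BL} for rigorous work near that scale, and \cite{CLM} for random $\al$.

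\begin{cor}\label{VARCOR}
Let $k\geq2$, let $\al$ be of Roth type, and let $\ve>0$.
For $T$ large and $T^{-k}\leq\delta\leq T$,
\begin{align*}
\frac{\int(n_\phi(t)-\overline n_\phi(t))^2\rho(t/T^2)\,dt}
{\int\overline n_{\phi^2}(t)\,\rho(t/T^2)\,dt}
=1+O\Bigl(T^\ve\bigl((\delta/T)^{\frac2{k+1}}+T^{-\frac13}\bigr)\Bigr).
\end{align*}
\end{cor}

\begin{remark}
Two problems are not solved here. We do not determine $\eta_2(\al)$: the exponent $\frac12$
comes from estimating Kloosterman sums one at a time in Section~\ref{BSEC}.
Also, all our results concern two-point statistics. They do not give the gap
distribution predicted by Berry and Tabor.
\end{remark}

\section{Some notation}

We write $e(t)=e^{2\pi it}$, and $|\cdot|$ is the Euclidean norm.
Implied constants may depend on $k$, $C$ and $\ve$, except that the constant in an
exponent $O(\ve)$ depends on $k$ alone. Since $\ve$ is arbitrary, it suffices to prove
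\eqref{MAIN1RES} with $T^{O(\ve)}$ in place of $T^\ve$, both as a factor and in the
definition of $E$. In doing so we assume, as we may, that $T$ is large, that
$\al\in[0,1]^k$, and that $S_\nu(F)\leq1$ with $\nu$ large.
A quantity is \textit{negligible} if it is $O(T^{-A})$ for any prescribed $A$, once
sufficiently many derivatives are controlled.

For $d\geq1$ put
\begin{align*}
\Lambda_d=\bigl\{(\vp,s)\in\Z^k\times\R\: :\: s\in d|\vp|^2-2\vp\cdot\al+2\Z\bigr\}.
\end{align*}
As $|\vp|^2\equiv p_1+\cdots+p_k\bmod2$, the condition says that
$s\in2\Z-2\vp\cdot\al_d$, where $\al_d=\al+\frac d2(1,\ldots,1)$.
So $\Lambda_d$ is a lattice of covolume $2$ which depends only on the parity of $d$.
Every $(\vp,s)\in\Lambda_d$ satisfies $|s|\geq\langle2\vp\cdot\al\rangle$.

To $\vv=(\vh,s)\in\Lambda_1$ we attach the integer
$z(\vv)=\frac12(s+2\vh\cdot\al-|\vh|^2)$. Then $d\Lambda_d\subset\Lambda_1$, and
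\begin{align}\label{DLAMBDA}
\vv\in d\Lambda_d\quad\Longleftrightarrow\quad d\mid\vh\ \text{ and }\ d\mid z(\vv).
\end{align}
If $\vh\neq\bn$, let $a(\vv)=\gcd(h_1,\ldots,h_k)$, and define
\begin{align*}
w(\vv)=\begin{cases}a(\vv)&\text{if }a(\vv)\mid z(\vv),\\0&\text{otherwise.}\end{cases}
\end{align*}
Sums involving $w$ run over the points of $\Lambda_1$ with $\vh\neq\bn$.

\section{Diophantine conditions and successive minima}\label{DIOPHSEC}

\begin{lem}\label{TYPELEM}
Let $\delta\leq T$. If $\al$ is $\kappa$-Diophantine, then
$\sigma(T,\delta)\gg_{\al}(\delta^\kappa T)^{1/(1+\kappa)}$.
If $\al$ is $\kappa'$-LFD, then $L(T,\delta)\ll_{\al}T^2(\delta/T)^{2/(1+\kappa')}$.
\end{lem}
\begin{proof}
In the definition of $\sigma$, use the entry $q\delta$ if
$q\geq(T/\delta)^{1/(1+\kappa)}$, and the other entry for smaller $q$.
In the definition of $L$, use the entry $T/|\vp|$ if
$|\vp|\geq(T/\delta)^{1/(1+\kappa')}$, and the other entry for smaller $|\vp|$.
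\end{proof}

In particular, if $\al$ is of Roth type and $T^{-k}\leq\delta\leq T$, then
\begin{align}\label{ROTH}
\sigma(T,\delta)\gg_{\al}T^{-\ve}U,\qquad L(T,\delta)\ll_{\al}T^\ve U^2,
\qquad\text{where }U:=(\delta T^k)^{\frac1{k+1}}.
\end{align}
Hence \eqref{MAIN1ROTH} follows from \eqref{MAIN1RES}.

Given $H,\Delta>0$, we use the norm $\|(\vh,s)\|=\max(|\vh|/H,|s|/\Delta)$ on $\R^{k+1}$.
We need some standard facts from the geometry of numbers \cite[Ch.\ V, VIII]{Cassels}.
A lattice with successive minima $\lambda_1\leq\lambda_2\leq\cdots$ has a \textit{reduced}
basis $\vv_1,\vv_2,\ldots$, for which $\|\vv_i\|\asymp\lambda_i$ and
$\|\sum n_i\vv_i\|\asymp\max|n_i|\lambda_i$.
It therefore has $O(\prod(1+R/\lambda_i))$ points of norm at most $R$.
The product of the minima is comparable to the covolume divided by the volume of the
unit ball. The largest minimum is comparable to the reciprocal of the first minimum of
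the dual lattice.

\begin{lem}\label{MINLEM}
Put $\sigma=\sigma(H,\Delta)$. Every non-zero vector of the lattice dual to $\Lambda_d$
has dual norm at least $\sigma/4$. The minima of $\Lambda_d$ satisfy
$\lambda_{k+1}\ll\sigma^{-1}$ and
\begin{align}\label{MINRES}
(\lambda_1\cdots\lambda_j)^{-1}\ll\Delta H^k\sigma^{j-k-1}\qquad(0\leq j\leq k+1).
\end{align}
\end{lem}
\begin{proof}
The dual vectors are $(\vn+q\al_d,q/2)$ with $\vn\in\Z^k$ and $q\in\Z$, and the dual norm
is $H|\vn+q\al_d|+\Delta|q|/2$. For $q=0$, $\vn\neq\bn$, this is at least $H$.
For $q\neq0$ it is at least $\frac14\max(2|q|\Delta,H\langle2q\al\rangle)$.
This gives the first two claims. The last follows from
$\lambda_1\cdots\lambda_{k+1}\asymp(\Delta H^k)^{-1}$.
\end{proof}

The next lemma is a variant of \cite[Lemma 3.2]{SV} with no Diophantine hypothesis.

\begin{lem}\label{SUMLEM}
Let $\beta\in\R$, $X>0$, and $u_j=\min\bigl(X/j^2,1/(j\langle j\beta\rangle)\bigr)$.
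With $u=\sup_{j\geq1}u_j$, we have $\sum_{j\leq J}u_j\ll u\log^2(2+J)$.
\end{lem}
\begin{proof}
Let $J_0$ be the least positive integer with $X/J_0^2\leq u$. For $1\leq j<J_0$ we must
have $\langle j\beta\rangle\geq1/(uj)$. Consider a dyadic range $K\leq j<2K$.

If $2K\leq J_0$, the points $j\beta$ with $0\leq j<2K$ are $1/(2uK)$-separated modulo $1$.
So the range contributes $O(u\log2K)$.
If $2K>J_0$, divide the range into $O(K/J_0)$ blocks of at most $J_0$ consecutive integers.
Within a block the points are $1/(uJ_0)$-separated, so the block contributes
$O(XK^{-2}+uJ_0K^{-1}\log2J_0)$. The total is again $O(u\log2K)$.
\end{proof}

\section{Fourier decomposition along hyperplanes}

Put $\vh=\vm-\vm'$ and $\vy=\vm'+\frac12\vh-\al$, so that $Q=2\vh\cdot\vy$.
Poisson summation in $\vm'$ gives
\begin{align}\label{POISSON}
N=\sum_{\vh\neq\bn}\sum_{\vxi\in\Z^k}e\bigl(\vxi\cdot(\tfrac12\vh-\al)\bigr)I(\vh,\vxi),
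\end{align}
where
\begin{align*}
I(\vh,\vxi)=\int_{\R^k}F\Bigl(\frac{\vh}T,\frac{\vy}T,\frac{2\vh\cdot\vy}\delta\Bigr)
e(-\vxi\cdot\vy)\,d\vy.
\end{align*}
The series converges absolutely. We write $N=N_A+N_B$, where $N_A$ contains the terms
with $\vh\wedge\vxi=0$.

\begin{lem}\label{LINELEM}
Let $\vh=a\vp$ with $a\geq1$ and $\vp$ primitive, and let $\vxi_0\in\Z^k$.
The terms of \eqref{POISSON} with this $\vh$ and with $\vxi\in\vxi_0+\Z\vp$ add up to
\begin{align}\label{LINERES}
\frac1{|\vp|}\sum_{s\,:\,(\vh,s)\in a\Lambda_a}\ \int_{2\vh\cdot\vy=s}
F\Bigl(\frac{\vh}T,\frac{\vy}T,\frac s\delta\Bigr)
e\bigl(\vxi_0\cdot(\tfrac12\vh-\al-\vy)\bigr)\,d\vy,
\end{align}
where $d\vy$ is Euclidean measure on the hyperplane.
\end{lem}
\begin{proof}
Let $\psi(t)$ be $|\vp|^{-1}$ times the integral in \eqref{LINERES}, taken at $s=2at$.
Put $t_0=\vp\cdot(\frac12\vh-\al)$. The term with $\vxi=\vxi_0+b\vp$ equals
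$\widehat\psi(b)e(bt_0)$, and so the terms add up to $\sum_{j\in\Z}\psi(j+t_0)$.
The resulting values $s=2aj+|\vh|^2-2\vh\cdot\al$ are exactly those with
$(\vh,s)\in a\Lambda_a$.
\end{proof}

For $\vx\neq\bn$ define
\begin{align}\label{WDEF}
W(\vx,s)=\frac1{|\vx|}\int_{\vx^\perp}
F\Bigl(\vx,\vy+\frac{\delta s\,\vx}{2T^2|\vx|^2},s\Bigr)\,d\vy.
\end{align}
Take $\vxi_0=\bn$ in the lemma, and slice the integral $M$ by the same hyperplanes.
We obtain
\begin{align}\label{NAM}
N_A=T^{k-2}\sum_{\vv=(\vh,s)}w(\vv)\,W\Bigl(\frac{\vh}T,\frac s\delta\Bigr),\qquad
M=\frac{T^{k-2}}2\int_{\R^{k+1}}W\Bigl(\frac{\vh}T,\frac s\delta\Bigr)\,d\vh\,ds.
\end{align}

\section{Lattice points with a large common divisor}\label{GCDSEC}

In the following lemma it is essential that $Y$ appears only through $Y^\ve$.

\begin{lem}\label{GCDLEM}
Let $\pi:\Z^{k+1}\to\Z^k$ be a surjective homomorphism with kernel $\Z\vu$, where
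$|\vu|\leq Y$. Let $K\subset[-Y,Y]^{k+1}$ be an axis-parallel cube of side $S\geq1$.
Then for every $D>0$,
\begin{align*}
\#\bigl\{\vn\in K\cap\Z^{k+1}\: :\:\pi(\vn)\neq\bn,\ \gcd\pi(\vn)>D\bigr\}
\ll Y^\ve S^2(1+S/D)^{k-1}.
\end{align*}
\end{lem}
\begin{proof}
Let $\vn$ be such a point and put $f=\gcd\pi(\vn)$. Since $\pi$ is surjective,
$\vn\equiv t\vu\bmod f$ for some $t\in\Z$. Since $\pi(\vn)\neq\bn$, some minor
$n_iu_j-n_ju_i$ is non-zero. By symmetry it suffices to count the points with
$n_1u_2-n_2u_1\neq0$. Note that $f$ divides this minor.

The number $g=\gcd(f,u_1,u_2)$ takes $O(Y^\ve)$ values; fix one of them.
As $g$ divides $n_1$ and $n_2$, there are $O((1+S/g)^2)$ choices of $(n_1,n_2)$.
For each there are $O(Y^\ve)$ choices of $f$. Now fix $n_1$, $n_2$ and $f$.

Suppose first that $g\leq2S^2$. The congruences $tu_1\equiv n_1$, $tu_2\equiv n_2\bmod f$
determine $t$ modulo $f/g$. Hence $\vn$ lies in one of at most $g$ classes modulo $f$,
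and there are $O(g(1+S/D)^{k-1})$ possibilities for $\vn$.
This is acceptable, because $g(1+S/g)^2\ll S^2$.

Suppose next that $g>2S^2$. The difference of two admissible points is congruent to a
multiple of $\vu$ modulo $f$. So the $2\times2$ minors of two such differences are
divisible by $f$. They have modulus at most $2S^2<f$, and therefore vanish.
All admissible points are thus collinear, and there are $O(S)$ of them.
In this case there were only $O(1)$ choices of $(n_1,n_2)$.
\end{proof}

\section{Extracting the leading term}

\begin{prop}\label{LEADPROP}
Let $T^{-2k}\leq H,\Delta\leq T^{2k}$ and $\vv_0\in\R^{k+1}$, $|\vv_0|\leq T^{2k}$.
Let $G(\vh,s)$ be supported in $\|\vv-\vv_0\|\leq1$ and vanish when $\vh=\bn$.
Assume that the derivatives of $(\vx,s)\mapsto G(H\vx,\Delta s)$ are $O(1)$ up to a
sufficiently high order. Put $\sigma=\sigma(H,\Delta)$ and $D=\sigma T^{-\ve}$. Then
\begin{align*}
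\sum_{\vv}w(\vv)G(\vv)=\frac12\int_{\R^{k+1}}G
+\sum_{a(\vv)>D}w(\vv)G(\vv)+O\bigl(T^{O(\ve)}\Delta H^k\sigma^{1-k}\bigr).
\end{align*}
\end{prop}
\begin{proof}
If $D<1$, the two sums agree and the integral is absorbed by the error term.
Assume $D\geq1$. For $d,f\geq1$ let
$\Lambda_{d,f}=\{(\vh,s)\in d\Lambda_d\: :\: df\mid\vh\}$.
This is a lattice of covolume $2d^{k+1}f^k$, and it contains $df\Lambda_d$.
By \eqref{DLAMBDA}, for $\vv\in\Lambda_1$ with $\vh\neq\bn$,
\begin{align*}
\sum_{d,f\,:\,\vv\in\Lambda_{d,f}}d\,\mu(f)
=\sum_{d\mid(a(\vv),z(\vv))}d\sum_{f\mid a(\vv)/d}\mu(f)=w(\vv).
\end{align*}
Let $w_D(\vv)$ be the sum on the left, restricted to $df\leq D$.
Then $w_D(\vv)=w(\vv)$ whenever $a(\vv)\leq D$, and so
\begin{align}\label{SPLIT}
\sum_{\vv}wG=\sum_{\vv}w_DG+\sum_{a(\vv)>D}wG-\sum_{a(\vv)>D}w_DG.
\end{align}

If $df\leq D$, Lemma \ref{MINLEM} shows that all non-zero vectors dual to $\Lambda_{d,f}$
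have dual norm at least $\sigma/(4df)\geq T^\ve/4$. By Poisson summation, the first sum on
the right of \eqref{SPLIT} equals, up to a negligible error,
\begin{align*}
\sum_{df\leq D}\frac{d\,\mu(f)}{2d^{k+1}f^k}\int G
=\frac12\sum_{n\leq D}n^{-k}\sum_{f\mid n}\mu(f)\int G=\frac12\int G.
\end{align*}

By the divisor bound, the last sum in \eqref{SPLIT} is $\ll T^\ve\sum_{d\leq D}d\,R_d$.
Here $R_d$ counts the points $\vv'=(\vp,s)\in\Lambda_d$ with $\|d\vv'-\vv_0\|\leq1$,
$\vp\neq\bn$ and $\gcd\vp>D/d$.
In the coordinates given by a reduced basis of $\Lambda_d$, these points lie in a box with
sides $O(1/(d\lambda_i))$. Since $1/\lambda_i\gg\sigma$, the box is covered by
$O(\Delta H^k\sigma^{-k-1})$ cubes of side $S=\sigma/d\geq1$.

Apply Lemma \ref{GCDLEM} to each cube, with the map $(\vp,s)\mapsto\vp$.
We may take $Y=T^{O(1)}$, since the matrix of the reduced basis and its inverse have
entries of size $T^{O(1)}$. As $S/(D/d)=T^\ve$, we get
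\begin{align*}
R_d\ll T^{O(\ve)}\Delta H^k\sigma^{1-k}d^{-2}.
\end{align*}
Summation over $d$ completes the proof.
\end{proof}

\section{The contribution from parallel frequencies}\label{ASEC}

\begin{prop}\label{APROP}
For $T^{-k}\leq\delta\leq T$,
\begin{align*}
N_A-M\ll T^{k-2+O(\ve)}\bigl(\delta T^k\sigma(T,\delta)^{1-k}+L(T,\delta)\bigr).
\end{align*}
\end{prop}
\begin{proof}
Fix a smooth function $\chi_0$ on $\R^k$ with $\chi_0=1$ for $|\vx|\leq\frac12$ and
$\chi_0=0$ for $|\vx|\geq1$. With $\chi_1(\vx)=\chi_0(\vx/2)-\chi_0(\vx)$ we have
\begin{align*}
1=\chi_0(T\vx)+\sum_r\chi_1(\vx/r),\qquad r=2^i/T,\ i\geq0.
\end{align*}
Insert this in \eqref{NAM}, with $\vx=\vh/T$. The first piece contributes nothing to $N_A$.
Since $W\ll|\vx|^{-1}$, it contributes $O(T^{k-2}\delta T)$ to $M$.
This is acceptable because $\sigma(T,\delta)\leq T$.

There remain $O(\log T)$ pieces, with $1/T\leq r\ll1$. For $|\vx|\asymp r$ the shift in
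\eqref{WDEF} is $O(\delta/(T^2r))=O(1)$. Hence
\begin{align*}
G(\vh,s)=r\,\chi_1\bigl(\vh/(rT)\bigr)\,W(\vh/T,s/\delta)
\end{align*}
satisfies the hypotheses of Proposition \ref{LEADPROP}, with $H=2rT$, $\Delta=C\delta$ and
$\vv_0=\bn$. We have $\sigma=\sigma(H,\Delta)\gg r\sigma(T,\delta)$, and therefore
\begin{align}\label{RESCALE}
r^{-1}\Delta H^k\sigma^{1-k}\ll\delta T^k\sigma(T,\delta)^{1-k}.
\end{align}
So it only remains to estimate $r^{-1}\sum_{a(\vv)>D}w|G|$, which is
\begin{align}\label{BIGA}
\ll r^{-1}\sum_{a>D}a\cdot\#\bigl\{(\vp,s)\in\Lambda_a\: :\:\vp\text{ primitive},\
\|(\vp,s)\|\leq1/a\bigr\}.
\end{align}
Only $a\leq H$ contribute. We fix the parity of $a$, and hence the lattice $\Lambda_a$.

For $a\leq1/\lambda_2$ the cardinality is
$\ll\sum_{j=2}^{k+1}a^{-j}(\lambda_1\cdots\lambda_j)^{-1}$.
By \eqref{MINRES}, these $a$ contribute
\begin{align*}
\ll r^{-1}\sum_{j=2}^{k+1}\Delta H^k\sigma^{j-k-1}D^{2-j}\log T
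\ll T^{O(\ve)}r^{-1}\Delta H^k\sigma^{1-k},
\end{align*}
and \eqref{RESCALE} applies.

For $a>1/\lambda_2$, the only points that can occur are $\pm(\vp,s)$, where $(\vp,s)$ is a
shortest vector, and they occur only if $\vp\neq\bn$. Their contribution to \eqref{BIGA} is
\begin{align*}
\ll r^{-1}\lambda_1^{-2}\leq r^{-1}\frac H{|\vp|}
\min\Bigl(\frac H{|\vp|},\frac\Delta{\langle2\vp\cdot\al\rangle}\Bigr)\ll L(T,\delta).
\end{align*}
This proves the proposition.
\end{proof}

\section{The contribution from the remaining frequencies}\label{BSEC}

Together with Proposition \ref{APROP}, the following bound proves Theorem \ref{MAIN1}.

\begin{prop}\label{BPROP}
For $T^{-k}\leq\delta\leq T$ we have both
\begin{align}\label{B1}
N_B&\ll T^{k-2+O(\ve)}\bigl(\delta T^k\sigma(T,\delta)^{1-k}+L(T,\delta)+\delta T^2\bigr),
\\\label{B2}
N_B&\ll T^{k-2+O(\ve)}\bigl(L(T,\delta)+\delta^{-1/2}T^{3/2}\bigr).
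\end{align}
The last term in \eqref{B2} is present only if $\delta\leq T^{O(\ve)}$.
\end{prop}

\subsection{Reduction to planes of small height}
For fixed $\vh=a\vp$, the class $\vxi+\Z\vp$ is determined by
$\omega=\vh\wedge\vxi\in\wedge^2\Z^k$. The component $\vxi^\perp$ of $\vxi$ orthogonal to
$\vh$ has length $|\omega|/|\vh|$. Integrating by parts along the hyperplane, we see that
the integral in \eqref{LINERES} is
\begin{align}\label{DECAY}
\ll_A T^{k-1}\bigl(1+T|\omega|/|\vh|\bigr)^{-A}.
\end{align}
It vanishes unless $|\vh|\leq CT$ and $|s|\leq C\delta$.
So the classes with $T|\omega|/|\vh|>T^\ve$ have negligible total contribution.
All other classes with $\omega\neq0$ satisfy $|\omega|\leq CT^\ve$ and
$|\vh|\geq T^{1-\ve}$. With $\chi(\vx)=1-\chi_0(T^\ve\vx)$, it therefore suffices to prove
\eqref{B1} and \eqref{B2} for each of the $T^{O(\ve)}$ sums
\begin{align*}
B_\omega=\sum_{\vh\wedge\vxi=\omega}\chi(\vh/T)\,
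e\bigl(\vxi\cdot(\tfrac12\vh-\al)\bigr)I(\vh,\vxi),\qquad0<|\omega|\leq CT^\ve.
\end{align*}
In a non-empty sum $B_\omega$, all pairs $\vh,\vxi$ span the same rational plane $\Pi$.

We now prove \eqref{B1}. Since $a$ divides $\omega$, we have $|\vp|\gg T^{1-2\ve}$.
By Lemma \ref{LINELEM} and \eqref{DECAY}, $B_\omega\ll T^{k-2+2\ve}R$.
Here $R$ counts the points of $\Lambda_1\cap(\Pi\times\R)$ with $\vh\neq\bn$ and norm at
most $1$, where $H=CT$ and $\Delta=C\delta$.

Let $\lambda_1'\leq\lambda_2'\leq\lambda_3'$ be the minima of this rank three lattice.
Its covolume is at least $2$, so $(\lambda_1'\lambda_2'\lambda_3')^{-1}\ll\delta T^2$.
If $\lambda_2'>1$, the points counted are multiples of a single vector, and
$R\ll L(T,\delta)$. Otherwise, by $\lambda_i'\geq\lambda_i$ and \eqref{MINRES},
\begin{align*}
R\ll(\lambda_1'\lambda_2')^{-1}+(\lambda_1'\lambda_2'\lambda_3')^{-1}
\ll\delta T^k\sigma(T,\delta)^{1-k}+\delta T^2.
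\end{align*}
This gives \eqref{B1}.

\subsection{An exponential sum}
For integers $m,n,\ell$ and $q\geq1$, put
\begin{align*}
K(m,n,\ell;q)=\sum_{\substack{x,y\bmod q\\xy\equiv\ell\bmod q}}e\Bigl(\frac{mx+ny}q\Bigr).
\end{align*}

\begin{lem}\label{KLEM}
Let $c\geq1$ and $\ell\neq0$, and let $(m',n',\ell')\equiv(m,n,\ell)\bmod c$. Then
\begin{align*}
K(m',n',\ell';2c)\ll|\ell|^3(m,c)^{1/2}c^{1/2+\ve}.
\end{align*}
If $m=0$, then also $K(m',n',\ell';2c)\ll\ell^2(n,c)$.
\end{lem}
\begin{proof}
Put $q=2c$. Sort the terms according to $r=(y,q)$, which must divide $\ell'$.
If $y=ry'$, then $x\equiv(\ell'/r)\overline{y'}\bmod q/r$, and the sum over $x$ vanishes
unless $r\mid m'$. This gives a form of Selberg's identity,
\begin{align*}
K(m',n',\ell';q)=\sum_{r\mid(m',\ell',q)}r\,S\bigl(m'\ell'/r^2,n';q/r\bigr),
\end{align*}
where $S$ is the Kloosterman sum. We have $(\ell',q)\leq2|\ell|$ and
$(m',q)\leq2(m,c)$. The first claim now follows from Weil's bound
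$|S(a,b;q)|\leq\tau(q)(a,b,q)^{1/2}q^{1/2}$ \cite[Cor.\ 11.12]{IK}.

If $m=0$ we may assume $m'\in\{0,c\}$. For $m'=0$, each $S$ is a Ramanujan sum.
For $m'=c$, the modulus $2c/r$ is even, so $\overline{y'}$ is odd, and each $S$ is a
Ramanujan sum up to sign. In both cases $|S|\leq(n',q)\leq2(n,c)$.
\end{proof}

\subsection{Proof of \eqref{B2}}
Choose a reduced basis $\vb_1,\vb_2$ of $\Pi\cap\Z^k$ for the Euclidean norm.
Then $1\leq|\vb_i|\ll T^\ve$, and $\omega=\ell\,\vb_1\wedge\vb_2$ with
$1\leq|\ell|\ll T^\ve$. Write
\begin{align*}
\vh=x_1\vb_1+x_2\vb_2,\qquad\vxi=c\,\vb_1+d\,\vb_2,\qquad x_1d-x_2c=\ell.
\end{align*}
Insert a smooth partition of unity $1=\varphi(d/c)+\widetilde\varphi(c/d)$, with both
functions supported in $[-2,2]$. By symmetry we need only treat the first part,
where $c\neq0$.

We first describe the weight. Put $\vx=\vh/T$ and $\vxi=t\vh+\vxi^\perp$.
Then $T\vxi^\perp=\veta(\vx)$, where $\veta(\vx)$ is the vector in $\Pi\cap\vx^\perp$ with
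$\vx\wedge\veta(\vx)=\omega$. Slicing by the hyperplanes $2\vh\cdot\vy=\delta s$ gives
$\chi(\vx)I(\vh,\vxi)=\delta T^{k-2}\Psi(\vx,\delta t)$, where
\begin{align*}
\Psi(\vx,u)=\frac{\chi(\vx)}{2|\vx|}\int_\R\int_{\vx^\perp}
F\Bigl(\vx,\vy+\frac{\delta s\,\vx}{2T^2|\vx|^2},s\Bigr)
e\bigl(-\veta(\vx)\cdot\vy-\tfrac12us\bigr)\,d\vy\,ds.
\end{align*}
This function is supported in $T^{-\ve}\ll|\vx|\leq C$ and is $\ll_A T^\ve(1+|u|)^{-A}$.
Each differentiation multiplies this bound by at most $T^{O(\ve)}$.
Since $|\vxi^\perp|\ll T^{2\ve-1}$, we have $|t|\gg|c|/T$.
Put $X=T/\delta$. Up to a negligible error we may then assume that $|c|\leq XT^\ve$.

Fix such a $c$. Substitute $x_2=(x_1d-\ell)/c$ and regard
\begin{align*}
J(x_1,d)=\varphi(d/c)\,\Psi(\vx,\delta t)
\end{align*}
as a function of two real variables. It is supported in $|x_1|\ll T$, $|d|\leq2|c|$.
We have
\begin{align*}
\vx=\frac{x_1}T\vb_1+\Bigl(\frac{x_1}T\,\frac dc-\frac{\ell}{cT}\Bigr)\vb_2,\qquad
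\delta t=\frac cX\,\frac{(\vb_1+\frac dc\vb_2)\cdot\vx}{|\vx|^2}.
\end{align*}
Hence each derivative of $J$ with respect to $x_1/T$ or $d/c$ costs a factor $T^{O(\ve)}$.

Put $q=2|c|$ and $\beta=\vb_2\cdot\al$. Prescribing the parity of $x_2$ amounts to a
congruence $x_1d\equiv\ell'\bmod q$, with $\ell'\in\{\ell,\ell+c\}$.
The sign $e(\frac12\vxi\cdot\vh)$ is then a function of $(x_1,d)$ modulo $2$, which we
expand in the characters $e(\frac12(i_1x_1+i_2d))$, $i_1,i_2\in\{0,1\}$.
By Poisson summation modulo $q$, the contribution of $c$ to $B_\omega$ is a bounded linear
combination of the expressions
\begin{align*}
\frac{\delta T^{k-2}}{q^2}\sum_{m,n\in\Z}K\bigl(m+i_1|c|,\,n+i_2|c|,\,\ell';q\bigr)\,
\widehat J\Bigl(\frac mq,\frac nq+\beta\Bigr).
\end{align*}
Here $\widehat J\ll T^{1+\ve}|c|$. For a suitable $Z=T^{O(\ve)}$ with $Z\geq T^\ve$,
the terms outside the range
\begin{align*}
|m|\leq Z|c|/T,\qquad|n+q\beta|\leq Z
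\end{align*}
are negligible.

Terms with $m\neq0$ occur only if $T/Z\leq XT^\ve$, that is, only if
$\delta\leq T^{O(\ve)}$. We use Lemma \ref{KLEM} and the bound
$\sum_{1\leq m\leq Y}(m,c)\leq\tau(|c|)Y$. These terms contribute
\begin{align*}
\ll\delta T^{k-2+O(\ve)}\sum_{1\leq c\leq XT^\ve}c^{1/2}
\ll T^{k-2+O(\ve)}\delta^{-1/2}T^{3/2}.
\end{align*}

The terms with $m=0$ contribute
\begin{align}\label{MZERO}
\ll\delta T^{k-1+O(\ve)}\sum_{1\leq c\leq XT^\ve}\ \sum_{|n+2c\beta|\leq Z}\frac{(n,c)}c.
\end{align}
Write $r=(n,c)$ and $c=jr$, so that the summand is $1/j$.
Then $\langle2j\beta\rangle\leq Z/r$, and hence
$r\leq Z\min(X/j,1/\langle2j\beta\rangle)$.
For given $j$ and $r$ there are $O(Z)$ values of $n$. So \eqref{MZERO} is
\begin{align*}
\ll T^{k-2+O(\ve)}\sum_{j\leq XT^\ve}\frac Tj
\min\Bigl(\frac Tj,\frac\delta{\langle2j\beta\rangle}\Bigr).
\end{align*}
Taking $\vp=j\vb_2$ in the definition of $L$, we see that the summand is
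$\ll T^{2\ve}L(T,\delta)$ for every $j\geq1$. By Lemma \ref{SUMLEM}, the whole sum is
$\ll T^{O(\ve)}L(T,\delta)$. This proves Proposition \ref{BPROP}, and with it
Theorem \ref{MAIN1}.\hfill$\square$

\section{The lower bound}\label{LOWERSEC}

We now prove Theorem \ref{MAIN2}. Let $\al$ be of Roth type and $\delta=T^\gamma$, so that
$U=(\delta T^k)^{1/(k+1)}$ is a positive power of $T$. In this section implied constants
may depend on $\al$ and $\gamma$, and $\|\cdot\|$ is the norm with $H=T$, $\Delta=\delta$.

\begin{lem}\label{SHORTLEM}
For large $T$ there is $\vv=(\vp,s)\in\Lambda_2$, with $\vp$ primitive, such that
\begin{align*}
T^{-O(\ve)}U^{-1}\leq|\vp|/T\leq\|\vv\|\leq T^{O(\ve)}U^{-1}.
\end{align*}
\end{lem}
\begin{proof}
By \eqref{ROTH} and Lemma \ref{MINLEM}, the vectors $(\vp_i,s_i)$ of a reduced basis of
$\Lambda_2$ have norm $\ll T^\ve/U$. The $k+1$ vectors $\vp_i$ generate $\Z^k$.
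So no prime divides two of them, and after relabelling we may assume that $\vp_1,\vp_2$
are linearly independent.

Let $g\leq T^{O(1)}$ be the greatest common divisor of the coordinates of
$\vp_1\wedge\vp_2$. A prime dividing $\vp_1+j\vp_2$ must divide $g$, and it confines $j$ to
one residue class. By the sieve of Eratosthenes, $\vp=\vp_1+j\vp_2$ is primitive for some
$1\leq j\ll T^\ve$. Put $s=s_1+js_2$. This gives the upper bound. Finally,
\begin{align*}
|\vp|^{-k-\ve}\ll|s|\leq T^{O(\ve)}\delta/U=T^{O(\ve)}(U/T)^k,
\end{align*}
which gives the lower bound.
\end{proof}

Suppose that Theorem \ref{MAIN2} fails for some $\eta>0$. The space $\cF$ is a Fr\'echet
space. By the uniform boundedness principle there is $\nu$ such that
\begin{align}\label{CONTRA}
N-M\ll S_\nu(F)\,T^{k-2-\eta}U^2\qquad\text{for all }F\in\cF,\ T\geq2.
\end{align}
Put $\theta=T^{-b}$, where $b>0$ is so small that $(\nu+1)b<\eta$ and $\theta U\geq T^b$.
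We take $\ve$ sufficiently small in terms of $b$ and $\eta-(\nu+1)b$.

Let $\vv=(\vp,s)$ be as in Lemma \ref{SHORTLEM}, and put
$(\vx_0,s_0)=\|\vv\|^{-1}(\vp/T,s/\delta)$. Then $|\vx_0|\geq T^{-O(\ve)}\geq2\theta$.
Fix a smooth $\varphi\geq0$ on $\R^{k+1}$ which is supported in $\max(|\vx|,|s|)\leq1$ and
equals $1$ when this maximum is at most $\frac12$. Fix also a radial Schwartz function
$\psi\geq0$ on $\R^k$ with $\psi(0)>0$, whose Fourier transform is supported in the ball of
radius $\frac14$. Define
\begin{align*}
F(\vx,\vy,s)=|\vx|\,\varphi\Bigl(\frac{\vx-\vx_0}\theta,\frac{s-s_0}\theta\Bigr)\psi(\vy).
\end{align*}
Then $F\in\cF$ and $S_\nu(F)\ll\theta^{-\nu}$.

If $\vh\wedge\vxi\neq0$ and $|\vh|\leq2T$, then $T|\vxi^\perp|\geq\frac12$, and the integral
in \eqref{LINERES} vanishes. Thus $N_B=0$.
The function $W$ in \eqref{WDEF} is non-negative, and $W\gg1$ within distance $\theta/2$ of
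$(\vx_0,s_0)$. Apply Proposition \ref{LEADPROP} to $G(\vh,s)=W(\vh/T,s/\delta)$, with
$H=\theta T$ and $\Delta=\theta\delta$. We have
$\sigma(H,\Delta)=\theta\sigma(T,\delta)$. By \eqref{NAM} and \eqref{ROTH},
\begin{align*}
T^{2-k}(N-M)=\sum_{a(\vv')>D}w(\vv')G(\vv')+O\bigl(T^{O(\ve)}\theta^2U^2\bigr).
\end{align*}
Here $D\ll\theta U$, by the case $j=0$ of \eqref{MINRES}.

All terms in the sum are non-negative. We keep only $\vv'=a\vv$, with $a$ even and
$\bigl|a\|\vv\|-1\bigr|\leq\theta/4$. These points lie in $a\Lambda_a$ and have
$w(\vv')=a>D$. There are $\gg\theta/\|\vv\|$ of them, so they contribute
$\gg\theta\|\vv\|^{-2}\geq T^{-O(\ve)}\theta U^2$. This exceeds the error term, and so
\begin{align*}
N-M\gg T^{k-2-O(\ve)}\,\theta\,U^2.
\end{align*}
Comparison with \eqref{CONTRA} gives $\theta^{\nu+1}\ll T^{-\eta+O(\ve)}$, a contradiction.
Theorem \ref{MAIN2} follows.\hfill$\square$

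\section{Application to spectral statistics}\label{APPLSEC}

\begin{proof}[Proof of Corollary \ref{EXPCOR}]
For $\delta=T^{2-k}$ we have $\delta T^k=T^2$. Also $E\leq T^{4-k}$, and $E\leq T^{3/2}$
when $k=2$. The first claim follows from \eqref{MAIN1RES} and Lemma \ref{TYPELEM}.
For $\al$ of Roth type, the first term of \eqref{MAIN1ROTH} corresponds to the exponent
$2-\frac4{k+1}=\frac{2(k-1)}{k+1}$. It dominates $E$ for $k\geq3$, since then
$4-k\leq\frac4{k+1}$. Theorem \ref{MAIN2} gives
$\eta_k(\al)\leq\frac{2(k-1)}{k+1}$ for every $k\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SCALECOR}]
Put $T=X^{1/2}$. By \eqref{MAIN1ROTH}, with $\ve'>0$ arbitrary,
\begin{align*}
\frac{N-M}{\delta T^{2k-2}}\ll_F T^{\ve'}
\Bigl((\delta T^k)^{-\frac{k-1}{k+1}}
+\min\bigl(T^{2-k},\delta^{-\frac32}T^{\frac32-k}\bigr)\Bigr).
\end{align*}
For small $\ve'$ this tends to zero in the stated ranges.
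Now $P(X,\delta)$ is the sum $N$ formed with the indicator function of
$\{|\vy\pm\frac12\vx|\leq1,\ |s|\leq1\}$. The corresponding integral is
\begin{align*}
\iint_{\substack{0\leq t,t'\leq X\\|t-t'|\leq\delta}}
\Bigl(\frac{kV_k}2\Bigr)^2(tt')^{\frac k2-1}\,dt\,dt'
\sim\frac{k^2V_k^2}{2(k-1)}\,\delta X^{k-1}.
\end{align*}
Between this indicator function and that of a slightly larger, or slightly smaller, dilate
of the same set we can place a fixed $F\in\cF$. This proves \eqref{SCALERES}.
Finally, if $\vm\neq\vm'$ and $\lambda_{\vm},\lambda_{\vm'}\leq X$, then
$|\lambda_{\vm}-\lambda_{\vm'}|\geq\langle2(\vm-\vm')\cdot\al\rangle\gg T^{-k-\ve}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{VARCOR}]
For $\vy,\vy'\in\R^k$ put
\begin{align*}
\Phi(\vy,\vy')=\frac1\delta\int_\R\phi\Bigl(\frac{|\vy|^2-t}\delta\Bigr)
\phi\Bigl(\frac{|\vy'|^2-t}\delta\Bigr)\rho\Bigl(\frac t{T^2}\Bigr)\,dt.
\end{align*}
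With sums running over $\Z^k-\al$, the numerator in the corollary is $\delta$ times
\begin{align}\label{EXPAND}
\sum_{\vy}\Phi(\vy,\vy)+\sum_{\vy\neq\vy'}\Phi(\vy,\vy')
-2\sum_{\vy}\int\Phi(\vy,\vy')\,d\vy'+\iint\Phi.
\end{align}
The functions $\Phi(\vy,\vy)$ and $\int\Phi(\vy,\vy')\,d\vy'$ are supported in
$|\vy|\asymp T$ and are smooth on the scale $T$. By Poisson summation, their sums equal
their integrals up to negligible errors.

The second sum in \eqref{EXPAND} is $N(F;T,\delta)$, where $F$ is the product of
\begin{align*}
\int_\R\phi(u)\,\phi(u-s)\,\rho\bigl(|\vy+\tfrac12\vx|^2-\delta T^{-2}u\bigr)\,du
\end{align*}
with a fixed cutoff in $\vx$ which equals $1$ on a large ball. For a suitable $C$ we have
$F\in\cF$, with norms bounded independently of $T$ and $\delta$. Moreover $M=\iint\Phi$.
Hence, up to a negligible error, the numerator equals
\begin{align*}
\delta\int\Phi(\vy,\vy)\,d\vy+\delta\,(N-M).
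\end{align*}
The first term is exactly the denominator, and it is $\asymp\delta T^k$.
We conclude by \eqref{MAIN1ROTH}, since $U^2/T^2=(\delta/T)^{2/(k+1)}$ and
$E/T^2\leq\min(\delta,(\delta T)^{-1/2})\leq T^{-1/3}$.
\end{proof}

\end{document}
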